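\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\numberwithin{equation}{section}

\title[Global attraction in the $\phi^4$ model]{Global attraction to stationary states in the variable-speed $\phi^4$ model with a generic local defect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the one-dimensional $\phi^4$ model with a propagation speed that varies on a bounded set, and with a smooth defect in the potential that is confined to a prescribed interval. We show that for almost every defect, every finite-energy solution converges in the local energy norm to a stationary solution. There is no smallness, symmetry, or spectral assumption, and the result extends to other scalar field models with nondegenerate vacua. The main step requires no genericity and applies to the classical $\phi^4$ equation: finite-energy orbits are precompact in the local energy norm, and all of their limits are $C^\infty$.
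\end{abstract}
\maketitle

\section{Introduction}

The $\phi^4$ equation is a basic example of a non-integrable field theory with a topological soliton. In an inhomogeneous medium it takes the form
\begin{equation}\label{e:main}
\partial_t^2\phi-c^2(x)\partial_x^2\phi+W'(\phi)+\partial_\phi V(x,\phi)=0,\qquad (t,x)\in\R\times\R,
\end{equation}
with $W(\phi)=\frac14(1-\phi^2)^2$. The speed $c$ is any smooth positive function equal to $1$ outside a bounded set. The \emph{defect} $V$ belongs to the Fr\'echet space
\[\cV=\{V\in\cS(\R^2;\R):\operatorname{supp}V\subset I\times\R\}\]
of Schwartz functions, where $I$ is a fixed compact interval, of any positive length. More generally, we allow any $W$ such that
\begin{equation}\label{e:W}
\begin{gathered}
W\in C^\infty(\R),\quad \min W=0,\quad W''>0\text{ at each zero of }W,\\
\text{and either }W\text{ is periodic or }\liminf_{|\phi|\to\infty}W(\phi)>0.
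\end{gathered}
\end{equation}
This includes the $\phi^6$ and sine-Gordon models. The zeros of $W$ are called vacua. The energy
\[\int\frac1{c^2}\left(\frac12\phi_t^2+\frac12c^2\phi_x^2+W(\phi)+V(x,\phi)\right)\dd x\]
is conserved. It controls $\int|\phi_x|\sqrt{W(\phi)}\dd x$, so by standard arguments finite-energy solutions are global and uniformly bounded.

For the $\phi^4$ model with $c\equiv1$ and $V\equiv0$, Kowalczyk, Martel and Mu\~noz \cite{KMM} proved that small odd perturbations of the kink $H(x)=\tanh(x/\sqrt2)$ tend to zero in the local energy norm. They conjectured that oddness is unnecessary. Snelson \cite{Sn} extended their theorem to even speeds close to $1$. Behind these results lies a more general expectation, formulated by Komech as the global attractor conjecture (see \cite{KKo}). For a generic Hamiltonian field equation without symmetries, it predicts that radiation drives \emph{every} finite-energy solution locally to a stationary state.

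In this paper, we prove this conjecture for the family \eqref{e:main}. The defect is the only generic parameter, so the equation outside $I$ is left as it is. It is convenient first to remove the speed. Put $y=\int_0^x\dd s/c(s)$, $b=\partial_yc/c$, and $\phi=\sqrt c\,\tilde\phi$. Then
\[c^2\phi_{xx}=\sqrt c\,\big(\tilde\phi_{yy}+(b_y/2-b^2/4)\tilde\phi\big).\]
The new defect $c^{-1}V(x,\sqrt c\,\tilde\phi)$ depends on $V$ through a linear homeomorphism onto the space $\cV$ of another interval. Returning to the old letters, we may therefore work with
\begin{equation}\label{e:F}
\phi_{tt}-\phi_{xx}+F(x,\phi)=0,\qquad F=F_0+\partial_\phi V.
\end{equation}
Here $F_0$ is a fixed smooth function, $F_0(x,\phi)=W'(\phi)$ for $|x|\ge R$, and $I\subset(-R,R)$.

Our first result holds for every speed and every defect, including $c\equiv1$, $V\equiv0$.

\begin{theorem}\label{t:smooth}
Assume \eqref{e:W}. Let $\phi$ be a finite-energy solution of \eqref{e:main}, and let $t_n\to\infty$. Along a subsequence, $(\phi,\phi_t)(t_n+t)$ converges strongly in $H^1_{\rm loc}\times L^2_{\rm loc}$, locally uniformly in $t$, to a finite-energy solution $(\psi,\psi_t)(t)$. Every such limit solution $\psi$ belongs to $C^\infty(\R^2)$.
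\end{theorem}

A Borel subset of $\cV$ is called \emph{shy} if some compactly supported probability measure on $\cV$ vanishes on all of its translates. This is the usual substitute for Lebesgue measure zero in infinite dimensions. Shy sets have empty interior, and countable unions of shy sets are shy \cite{HSY}. We can now state the main theorem.

\begin{theorem}\label{t:main}
Fix $W$ satisfying \eqref{e:W}, the speed $c$, and the interval $I$. There is a set $\mathcal N\subset\cV$, both meager and shy, with the following property. If $V\notin\mathcal N$, then for every finite-energy solution $\phi$ of \eqref{e:main} there are finite-energy stationary solutions $K_\pm$ such that
\[\lim_{t\to\pm\infty}\|(\phi(t)-K_\pm,\phi_t(t))\|_{H^1(-r,r)\times L^2(-r,r)}=0\qquad\text{for all }r>0.\]
\end{theorem}

In particular, these equations have no breathers or wobbling kinks of any size. Asymptotic stability follows with no assumption on parity, internal modes, threshold resonances, or the Fermi golden rule:

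\begin{corollary}\label{c:stab}
Let $V\notin\mathcal N$, and let $K$ be a finite-energy stationary solution such that $-c^2\partial_x^2+W''(K)+\partial_\phi^2V(x,K)$ has spectrum in $(0,\infty)$. Then every solution that starts close enough to $(K,0)$ in $H^1\times L^2$ remains close to it, and has $K_+=K_-=K$.
\end{corollary}

Such kinks exist for an open set of defects. For instance, let $c\equiv1$ and let $V=\zeta(x)(\phi-H(x))^2$ near the graph of $H$, with $0\le\zeta\not\equiv0$. Then $H$ is stationary with a positive linearization, and it persists under small changes of $V$.

Theorem \ref{t:main} cannot hold for all $V$ under \eqref{e:W}, because of the sine-Gordon breathers. The convergence is necessarily local, since kinks and radiation can escape. We do not know whether the conclusion holds for the $\phi^4$ model at $V=0$, so the conjecture of \cite{KMM} itself is not settled here. Nor do we treat genericity in the speed alone.

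We now describe the proof. As in \cite{MM,KK}, we study limit solutions. The difficulty is the region outside the defect. It may contain kinks, oscillons, and, as far as is known, exact breathers. The nonlinearity is also long range, so one cannot compare the solution there with a free wave. We must show that this region cannot keep absorbing and returning short waves, without describing its dynamics.

The conservation laws give a Lipschitz function $\Phi(t,x)$ whose Hessian is the stress-energy tensor. The usual virial argument would apply if $\Phi$ were convex in $t$, but nonlinear attraction can make the stress $\Phi_{tt}$ negative. We touch $\Phi$ from above with parabolas in $x$. At the contact points the energy density is automatically small, so a small-data virial estimate is available there. In effect, the solution selects its own virial weight. In Section \ref{s:vir} we deduce that $\Phi$ is convex up to an error $T^{2/3}$ on time intervals of length $T$. For limit solutions, $\Phi$ is then affine up to the same error (Section \ref{s:limit}), and this bounds $\iint\phi_x^2$ over the set of low energy density.

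In Section \ref{s:smooth} we show, by induction on $n$, that a wave of frequency $\lambda$ travels almost freely for a time $\lambda^n$ and spends most of that time in the low-density set. Its amplitude must then be $O(\lambda^{-(n-9/4)/4})$, which gives smoothness. The resulting bounds do not depend on $V$. In Section \ref{s:conclusion} we show that a limit solution that moves inside a random defect would transmit more information than these bounds allow. Section \ref{s:stat} supplies the fact needed to obtain a single stationary limit.

Several tools are adapted from other settings. The potential $\Phi$ is the Airy stress function; see \cite{Se} for its link with convexity. Sup-convolutions and contact sets come from the theory of viscosity solutions \cite{CC}. We use Shatah's normal form \cite{Sh}, and Lemma \ref{l:bilinear} is a bilinear virial estimate in the spirit of \cite{PV,IT}. A cancellation of the cubic virial term by time oscillation appears, for periodic solutions, in \cite{KM2}.

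We close with some related results. Asymptotic stability of kinks under small energy-space perturbations is known under various spectral and repulsivity conditions. See \cite{KM1,CM} for odd perturbations and \cite{KMMV,CLY} for general ones; the last two exclude the $\phi^4$ kink, which has a threshold resonance. Long-time dispersive bounds for odd perturbations of that kink are proved in \cite{DM}, and orbital stability with variable coefficients in \cite{AS}. The existence of small $\phi^4$ breathers is studied in \cite{KM2}; see also \cite{GGSZ}. The large-data results closest to ours are those of Komech \cite{K} and Komech and Komech \cite{KK}. They prove global attraction for one-dimensional wave and Klein-Gordon equations that are linear outside an interval and outside a point, respectively. For short-range nonlinearities in higher dimensions, Tao \cite{T} constructed compact attractors for Schr\"odinger equations, and Jia, Liu and Xu \cite{JLX} proved relaxation for radial defocusing waves with a generic potential. Theorem \ref{t:smooth} is a local, one-dimensional counterpart of \cite{T}.

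\section{Stationary solutions}\label{s:stat}

In this section we rule out continua of stationary solutions of \eqref{e:F}.

\begin{lemma}\label{l:stat}
For $V$ outside a meager and shy set, every connected subset of $H^1_{\rm loc}$ consisting of finite-energy stationary solutions has at most one element.
\end{lemma}

\begin{proof}
Since the vacua are nondegenerate, $2W=w^2$ for a smooth function $w$. If $K$ is stationary with finite energy, then $K'^2-2W(K)$ is constant and integrable on each component of $\{|x|\ge R\}$. Hence $K'=\pm w(K)$ at $x=-R$ and at $x=R$.

Fix $r\in\mathbb Q$ and two signs $\iota,\iota'$. Solve $K''=F(x,K)$ with data $(r,\iota w(r))$ at $x=-R$. On the open set of $V$ for which $K$ exists on $[-R,R]$, put $\Gamma(V)=K'(R)-\iota'w(K(R))$. The derivative of $\Gamma$ in a direction $\dot V$ is
\[\mathrm d\Gamma(V)\dot V=\int_I\zeta(x)\,\partial_\phi\dot V(x,K(x))\dd x,\]
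where $\zeta''=F_\phi(x,K)\zeta$, $\zeta(R)=1$, and $\zeta'(R)=\iota'w'(K(R))$. This functional is nonzero, because $\zeta$ cannot vanish on an interval.

Let $(V_i)$ be a dense sequence in $\cV$. Then $\{\Gamma=0\}$ is the union of the sets $\{\Gamma=0,\ \mathrm d\Gamma\,V_i\ne0\}$. Each of these meets every line parallel to $V_i$ in a countable set, so it is shy. It is also locally closed, hence nowhere dense.

Discard all these sets, for all $r,\iota,\iota'$. For the remaining $V$, the value $K(-R)$ is irrational for every finite-energy stationary solution. On a connected family this value is therefore constant. That leaves at most two solutions, and so at most one.
\end{proof}

\section{Virial arguments}\label{s:vir}

Fix an integer $E\ge1$, and let $J$ be $[0,\infty)$ or $\R$. Write $\partial_\pm=\partial_t\pm\partial_x$, $\Box=\partial_+\partial_-$, and
\[e=\tfrac12\phi_t^2+\tfrac12\phi_x^2+W(\phi),\qquad p=-\phi_t\phi_x,\qquad s=e-2W(\phi).\]
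An \emph{exterior solution} is a solution of $\Box\phi+W'(\phi)=0$ on $J\times(0,\infty)$, continuous in time in the local energy norm, such that
\[|\phi|\le E,\qquad \int_0^\infty e(t,x)\dd x\le E\quad\text{for }t\in J.\]
No boundary condition is imposed. In this section, constants depend only on $W$ and $E$.

The conservation laws $e_t+p_x=0$ and $p_t+s_x=0$ hold in distributions. Since $|p|\le e$,
\begin{equation}\label{e:cone}
\int_{a+r}^{b-r}e(t',x)\dd x\le\int_a^be(t,x)\dd x\qquad\text{if }a\ge0,\ |t'-t|\le r\le (b-a)/2.
\end{equation}
As $e,p,s\in L^\infty_tL^1_x$, there is no flux at infinity. We can thus define $\Phi$, up to a constant, by $\Phi_x=-\int_x^\infty e$ and $\Phi_t=\int_x^\infty p$. Then
\[|\Phi_t|,|\Phi_x|\le E,\qquad \Phi_{xx}=e,\quad\Phi_{tx}=-p,\quad\Phi_{tt}=s.\]

Choose $m_0\in(0,1]$ small. If the energy on an interval of length at least $1$ is at most $m_0$, then $\phi$ stays within $O(\sqrt{m_0})$ of a single vacuum $\phi_*$ there. In that case we write
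\[u=\phi-\phi_*,\qquad\mu^2=W''(\phi_*),\]
and $W(\phi)$ is comparable to $u^2$.

Fix an even $\theta\in C_c^\infty(-1,1)$ with $\int\theta^2=1$. Let $f^\ell$ be the space-time convolution of $f$ with $\ell^{-2}\theta(t/\ell)^2\theta(x/\ell)^2$, and put
\[M(t,x)=\int_{|x'-x|\le4\ell}e(t,x')\dd x'.\]
We begin with a virial estimate in regions of small energy.

\begin{lemma}\label{l:local}
There is $\ell_0\ge1$ such that the following holds for $\ell\ge\ell_0$. At any point at distance at least $4\ell$ from the boundary of the domain where $M\le m_0$,
\[s^\ell\ge\tfrac12(\phi_x^2)^\ell-C\frac M\ell\,(M^2+\ell^{-2}).\]
\end{lemma}

\begin{proof}
Move the point to the origin. By \eqref{e:cone}, each time slice of $Q=[-2\ell,2\ell]^2$ has energy at most $M$. On $Q$, the equation gives
\begin{equation}\label{e:stress}
s=u_x^2+\tfrac14\Box(u^2)+\tfrac12uW'(\phi)-W(\phi)=u_x^2+\tfrac14\Box(u^2)+\beta u^3+O(u^4)
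\end{equation}
for a constant $\beta$. Let $\Theta=\theta(t/\ell)\theta(x/\ell)$, and set
\[A=\|\Theta u_x\|_{L^2(Q)},\qquad B=\|\Theta u^2\|_{L^2(Q)},\qquad D=(M/\ell)^{1/2}.\]
Replacing $u$ by a bounded space-time translate changes $A$ and $B$ by $O(D)$, because $|\nabla\Theta|\lesssim\ell^{-1}$. Also, $|\iint\Theta^2\Box(u^2)|\lesssim D^2$.

To estimate the cubic term, we use that $u$ nearly changes sign after half a period. Let $\bar u$ be the convolution of $u$ in $x$ with $\theta^2$. Then $u-\bar u$ is an integral of bounded translates of $u_x$. Moreover $\bar u_{tt}+\mu^2\bar u=f$, where $|f|$ is controlled by an integral of bounded translates of $|u_x|+u^2$. With $h=\pi/(2\mu)$,
\[\bar u(t+h)+\bar u(t-h)=\frac1\mu\int_{-h}^h\sin\big(\mu(h-|t'|)\big)f(t+t')\dd t'.\]
So the functions $u_\pm=u(t\pm h,x)$ satisfy $\|\Theta(u_++u_-)\|_{L^2}\lesssim A+B+D$. Next,
\[\iint\Theta^2(u_+^3+u_-^3)=2\iint\Theta^2u^3+O(D^2),\qquad|u_+^3+u_-^3|\lesssim|u_++u_-|(u_+^2+u_-^2),\]
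where the first relation holds because second differences of $\Theta^2$ are $O(\ell^{-2})$. Inserting these bounds in \eqref{e:stress}, we get
\[\ell^2s^\ell\ge A^2-C(A+B+D)(B+D)\ge\tfrac34A^2-C(B^2+D^2).\]
Finally, the inequality $\|g\|_{L^\infty}^2\le\|g\|_{L^2}\|g'\|_{L^2}$ gives
\[B^2\lesssim M\int\|\Theta u\|_{L^\infty_x}^2\dd t\lesssim M(\ell M)^{1/2}(A+D).\]
Hence $\ell^2s^\ell\ge\frac12A^2-C(\ell M^3+D^2)$, which is the claim.
\end{proof}

Call $(\eta,\ell)$ \emph{admissible} if $\ell\ge\ell_0$ and $0<24\eta\ell\le m_0$, and put
\[q=\eta^2\ell^2+\ell^{-2}.\]
For $y\ge3E/\eta$ and $t$ at distance at least $4\ell$ from $\partial J$, define
\[\Psi(t,y)=\max_{|x-y|\le2E/\eta}\Big(\Phi^\ell(t,x)-\frac\eta2(x-y)^2\Big),\]
and let $X=X(t,y)$ be the largest maximizer. Since $|\Phi^\ell_x|\le E$, we have $|X-y|\le E/\eta$. Compare the value at $X$ with the values at $X\pm12\ell$. Together with \eqref{e:cone}, this gives
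\[144\eta\ell^2\ge\int(12\ell-|x-X|)_+\,e^\ell(t,x)\dd x\ge6\ell\,M(t,X).\]
Thus $M(t,X)\le24\eta\ell\le m_0$, and Lemma \ref{l:local} applies at $(t,X)$.

The function $\Psi(\cdot,y)$ is a maximum of functions with uniformly bounded second derivatives. So $\Psi_{tt}$ is a measure with nonnegative singular part. At each point of twice differentiability, $\Psi(\cdot,y)$ is touched from below by the function indexed by $X$, and therefore $\Psi_{tt}\ge s^\ell(t,X)$. We conclude that, in distributions,
\begin{equation}\label{e:Psi}
\Psi_{tt}\ge\tfrac12(\phi_x^2)^\ell(t,X)-Cq\,\frac{M(t,X)}\ell\ge-C'q\eta .
\end{equation}

\begin{proposition}\label{p:affine}
There is $C_0=C_0(W,E)$ with the following property. For each exterior solution with $J=[0,\infty)$ there is $p_\infty\in\R$ such that
\[|\Phi(t+T,x)-\Phi(t,x)-p_\infty T|\le C_0T^{2/3}+o(1)\qquad\text{as }t\to\infty,\]
locally uniformly in $T\ge0$ and $x\ge0$.
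\end{proposition}

\begin{proof}
We claim that on any time interval of length $T$, the function $\Phi(\cdot,x)$ exceeds its chord by at most $CT^{2/3}$. For bounded $T$ this follows from the Lipschitz bound. For large $T$, take $\ell=T^{1/3}$ and $\eta=\ell^{-2}$. Then \eqref{e:Psi} gives $\Psi_{tt}\ge-CT^{-4/3}$, while
\[|\Psi(t+4\ell,x+3E/\eta)-\Phi(t,x)|\lesssim T^{2/3}.\]
This proves the claim.

Let $D(a,b)$ be the slope of the chord over $[a,b]$. For $0\le a'\le a<b\le b'$, we have
\[D(a',b)-C(b-a)^{-1/3}\le D(a,b)\le D(a,b')+C(b-a)^{-1/3}.\]
Indeed, the claim gives this when the longer interval has length at most $2(b-a)$. The general case follows by doubling and summing a geometric series. The slopes are bounded, so the right inequality shows that $p_\infty=\lim_{t\to\infty}D(0,t)$ exists. By the Lipschitz bound, this limit is independent of $x$ and locally uniform in $x$. The proposition follows from
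\[D(0,t+T)-CT^{-1/3}\le D(t,t+T)\le p_\infty+CT^{-1/3}.\qedhere\]
\end{proof}

We say that an exterior solution with $J=\R$ is \emph{non-radiating} if, for some $p_\infty\in\R$,
\begin{equation}\label{e:nonrad}
|\Phi(t+T,x)-\Phi(t,x)-p_\infty T|\le C_0T^{2/3}\qquad\text{for all }t\in\R,\ T\ge0,\ x\ge0.
\end{equation}
This property is preserved by time reversal and by restriction to a smaller half-line. We need two of its consequences.

\begin{lemma}\label{l:strip}
Let $d\ge1$, $T\ge10d$, $x_0\ge-T/4$, and
\[S=\{T\le t-t_0\le2T,\ |x-x_0-(t-t_0)|\le d\}.\]
For a non-radiating solution,
\[\frac1T\iint_Se\lesssim d^{-1/3}+\frac dT.\]
For any exterior solution with $J=[0,\infty)$, the same bound holds for the upper limit as $t_0\to\infty$.
\end{lemma}

\begin{proof}
Choose $0\le\Theta\le1$ equal to $1$ on $S$, with $|\Theta_{tt}|\lesssim d^{-2}$, supported where $T/2\le t-t_0\le3T$ and $|x-x_0-(t-t_0)|\le2d$. This support lies in $\{x>0\}$. Since $W(\phi)\le e-p=\partial_+\Phi_x$, we have $\iint\Theta W(\phi)\lesssim d$. For each $x$, the function $\Theta(\cdot,x)$ is supported in an interval of length $4d$. So \eqref{e:nonrad}, or Proposition \ref{p:affine} in the second case, gives
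\[\iint\Theta s=\iint\Theta_{tt}\Phi=O(Td^{-1/3}).\]
Now use $e=s+2W(\phi)$.
\end{proof}

For a small constant $b_1>0$, define the set of low energy density
\[\cG=\Big\{(t,x):x\ge6E/\eta,\ \int_{|x'-x|\le r}e(t,x')\dd x'\le b_1\eta r\ \text{ for }\ell\le r\le5E/\eta\Big\}.\]

\begin{proposition}\label{p:virial}
Let $\phi$ be non-radiating, let $(\eta,\ell)$ be admissible, and let $Q$ be a square of side $L\ge1/\eta$. If $(Q\cap\cG)^+$ is the unit neighborhood of $Q\cap\cG$, then
\[\frac1L\iint_{(Q\cap\cG)^+}\phi_x^2\lesssim q+(q/L)^{1/4}.\]
\end{proposition}

\begin{proof}
Put $y_t(x)=x-\Phi_x^\ell(t,x)/\eta$, so that $y_t'=1-e^\ell/\eta$. At a maximizer we have $y_t(X(t,y))=y$ and $0\le y_t'\le1$. The area formula then gives
\begin{equation}\label{e:upper}
\int M(t,X(t,y))\dd y\le\int_{4\ell}^\infty M(t,x)\dd x\lesssim\ell.
\end{equation}

Let $\cG'$ be the set of points within $2\ell$ of $Q\cap\cG$ in the maximum norm. If $(t,x)\in\cG'$ and $b_1$ is small, then \eqref{e:cone} gives
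\[\int_{|x'-x|\le r}e^\ell(t,x')\dd x'\le Cb_1\eta r\le\eta r/2\qquad\text{for }0<r\le3E/\eta.\]
(For $r<\ell$, use the pointwise bound $e^\ell\lesssim b_1\eta$.) For $y=y_t(x)$, the function maximized in $\Psi(t,y)$ has derivative $\int_x^{x'}e^\ell-\eta(x'-x)$ at $x'$. This has the sign of $x-x'$, so $X(t,y_t(x))=x$. Also $y_t'(x)\ge1/2$. All these values $y_t(x)$ lie in one interval $A\subset[3E/\eta,\infty)$ of length $O(L)$. Hence, for each $t$,
\begin{equation}\label{e:lower}
\int_A(\phi_x^2)^\ell(t,X(t,y))\dd y\ge\frac12\int_{\{x:(t,x)\in\cG'\}}(\phi_x^2)^\ell\dd x.
\end{equation}

Let $T\ge L$. Test \eqref{e:Psi} against a nonnegative bump function of $t$, at scale $T$, equal to $1$ on the time range of $\cG'$. The bound \eqref{e:nonrad} passes to $\Phi^\ell$ and then to $\Psi$, so the left side contributes $O(T^{-1/3})$. Integrating over $y\in A$ and using \eqref{e:upper} and \eqref{e:lower}, we obtain
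\[\iint_{(Q\cap\cG)^+}\phi_x^2\le\iint_{\cG'}(\phi_x^2)^\ell\lesssim LT^{-1/3}+qT.\]
Take $T=\max(L,(L/q)^{3/4})$.
\end{proof}

\section{Limit solutions}\label{s:limit}

Let $\phi$ be a finite-energy solution of \eqref{e:F}. For some $E$, its restrictions to $x\ge R$ and $x\le-R$ are exterior solutions, after translation and reflection.

\begin{proposition}\label{p:limit}
The convergence statement of Theorem \ref{t:smooth} holds, and both exterior restrictions of the limit $\psi$ are non-radiating.
\end{proposition}

\begin{proof}
By the energy bound, a subsequence of $\phi_n=\phi(t_n+\cdot,\cdot)$ converges locally uniformly to a solution $\psi$. The equation then shows that
\begin{equation}\label{e:transport}
\partial_+\partial_-(\phi_n-\phi_j)\to0\quad\text{locally uniformly as }n,j\to\infty.
\end{equation}
Fix $d\ge1$ and $T\ge10d+4R$. Transport $\partial_-(\phi_n-\phi_j)$ along characteristics to the strip $\{T\le t\le2T,\ |x-t|\le d\}$. By Lemma \ref{l:strip},
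\[\limsup_{n,j\to\infty}\|\partial_-(\phi_n-\phi_j)(0)\|_{L^2(-d,d)}^2\lesssim d^{-1/3}+d/T.\]
Let $T\to\infty$ and then $d\to\infty$. It follows that $\partial_-\phi_n(0)$ converges in $L^2_{\rm loc}$. The left half-line gives the same for $\partial_+\phi_n(0)$. By \eqref{e:transport}, the convergence holds locally uniformly in time.

Finally, the functions $\Phi(t_n+t,x)-\Phi(t_n,0)$ are uniformly Lipschitz. By Proposition \ref{p:affine}, any limit of them satisfies \eqref{e:nonrad}. By the strong convergence, this limit has the same Hessian as the potential of $\psi$. The two therefore differ by an affine function.
\end{proof}

\begin{lemma}\label{l:wedge}
For a non-radiating solution, there is $x_1\ge0$ such that
\[\int_{x_1+|t|/8}^\infty e(t,x)\dd x\le m_0\qquad\text{for all }t\in\R.\]
\end{lemma}

\begin{proof}
By convexity in $x$ and \eqref{e:nonrad},
\[\int_{x+d}^\infty e(t)\le\frac{\Phi(t,x)-\Phi(t,x+d)}d\le\int_x^\infty e(0)+\frac{2C_0|t|^{2/3}}d.\]
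Take $x$ large, and $d=d_0+|t|/8$ with $d_0$ large.
\end{proof}

\section{Smoothness of non-radiating solutions}\label{s:smooth}

The purpose of this section is to prove the following quantitative statement.

\begin{proposition}\label{p:smooth}
There are constants $C_\alpha(W,E)$ such that every non-radiating solution satisfies, for some $x_2\ge0$ and all multi-indices $\alpha$,
\[|\partial_{t,x}^\alpha\phi|\le C_\alpha(W,E)\qquad\text{on }\{x\ge x_2+|t|/2\}.\]
\end{proposition}

Restrict and translate the solution so that $x_1=0$ in Lemma \ref{l:wedge}. On $\{x\ge|t|/8\}$ we then have $\phi=\phi_*+u$, with $u,u_t,u_x$ bounded in $L^\infty_tL^2_x$. We work in the wedges
\[\Omega_\kappa=\{x>\kappa\langle t\rangle\},\qquad\tfrac14\le\kappa\le\tfrac12,\qquad\langle t\rangle=(1+t^2)^{1/2}.\]

A \emph{$(\kappa,L)$-cutoff} is a real smooth function which is $O(1)$ together with each of its derivatives, and is supported in the intersection of $\Omega_\kappa$ with a square of side $O(L)$. It is \emph{slow} if each of its first and second derivatives is a $(\kappa,L)$-cutoff multiplied by
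\[\gamma(t)=\langle t\rangle^{-1}+L^{-1}.\]
Slow cutoffs are obtained by multiplying a smooth step function of $x/\langle t\rangle$ by a bump function at scale $L$. For $L\ge2$, the integral of $\gamma$ over an interval of length $O(L)$ is $O(\log L)$. Constants may now also depend on the bounds in these definitions and on the parameters $n,\kappa,\kappa'$ below. They do not depend on the solution, on the frequency, or on the position of the square.

Let $P_\lambda$, $\lambda=1,2,4,\dots$, be the inhomogeneous Littlewood-Paley projections in $x$. Mixed norms are in the order $L^p_tL^r_x$, and $O(\lambda^{-\infty})$ means $O(\lambda^{-N})$ for every $N$. We write $f_h(t,x)=f(t,x+h)$ and $\omega=(\mu^2-\partial_x^2)^{1/2}$.

The first lemma gives a small initial gain.

\begin{lemma}\label{l:start}
If $\chi$ is a cutoff and $A$ is an interval of length $\lambda^{1/3}$, then for all $t_0$,
\[\int_A|P_{\ge\lambda}\partial_x(\chi u)(t_0)|^2\dd x\lesssim\lambda^{-1/9}.\]
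\end{lemma}

\begin{proof}
Let $\lambda$ be large, and put $d=\lambda^{1/3}$ and $T=\lambda^{2/3}$. The kernel of $P_{\ge\lambda}$ has mass $O(\lambda^{-\infty})$ outside $[-1,1]$. We may thus assume that the center $x_0$ of $A$ satisfies $x_0\ge-d$. For $t\ge0$, set
\[g(t,x)=\chi(t_0,x)\,\partial_-u(t_0+t,x+t).\]
Then $g_t=-\chi(t_0,x)W'(\phi(t_0+t,x+t))$ is bounded in $H^1_x$. For $T\le t\le2T$, it follows that
\[\int_A|P_{\ge\lambda}g(0)|^2\lesssim\int_{|x-x_0|\le d}|g(t)|^2+(T/\lambda)^2.\]
Averaging in $t$ and applying Lemma \ref{l:strip} gives the bound $\lambda^{-1/9}$. Time reversal gives the same bound for $\chi\partial_+u$. The remaining term $\chi_xu$ is bounded in $H^1_x$.
\end{proof}

The second lemma says that a short wave crosses the lower frequencies of the solution transversally.

\begin{lemma}\label{l:bilinear}
There is $b_2>0$ such that the following holds for large $\lambda$ and $L\ge2$. Let $\chi$ be a slow $(\kappa,L)$-cutoff, $J$ an interval of length $O(L)$, and $\pi$ a probability measure in $x$. Suppose $(\partial_t-i\omega)Z=f$ on $J\times\R$, and that $Z$ has spatial frequencies in $[-16\lambda,-\lambda/16]$. Then, with all integrals over $J\times\R$,
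\begin{align*}
\sup_h\iint\big(\pi*(\chi^2u^2+\lambda^{-2}\chi^2e)\big)_h|Z|^2
&\lesssim\log L\,\|Z\|_{L^\infty L^2}^2+\sup_h\iint|f_h||Z|\\
&\quad+\lambda^{-2}\sup_h\iint\big(\pi*|P_{\ge b_2\lambda}\partial_x(\chi u)|^2\big)_h|Z|^2.
\end{align*}
\end{lemma}

\begin{proof}
Let $\mathcal T=(i\omega-\partial_x)^{-1}$ and $w=\mathcal TZ$. On the given frequencies, $\mathcal T$ is a convolution with a kernel of mass $O(\lambda^{-1})$. We have $\partial_+Z=-\mu^2w+f$ and $\partial_-w=Z+\mathcal Tf$. Therefore
\begin{equation}\label{e:current}
\partial_t(|Z|^2+\mu^2|w|^2)+\partial_x(|Z|^2-\mu^2|w|^2)=2\operatorname{Re}(\bar Zf+\mu^2\bar w\,\mathcal Tf).
\end{equation}
Put $\tilde e=\pi*(\chi^2e)$ and $\tilde p=\pi*(\chi^2p)$. The weight $a=\int_{-\infty}^x\tilde e_h$ is bounded, with $a_x=\tilde e_h$ and $a_t=-\tilde p_h+O(\gamma)$. Integrating \eqref{e:current} against $a$ produces the bulk term
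\[\iint(\tilde e-\tilde p)_h|Z|^2-\mu^2(\tilde e+\tilde p)_h|w|^2.\]
Define $A=\sup_h\iint(\tilde e-\tilde p)_h|Z|^2$ and $B=\sup_h\iint\tilde e_h|Z|^2$. Both are finite by Bernstein's inequality, and we obtain
\[A\lesssim\lambda^{-2}B+\log L\,\|Z\|_{L^\infty L^2}^2+\sup_h\iint|f_h||Z|.\]

Since $e-p=\frac12(\partial_+u)^2+W(\phi)$, we have
\[\chi^2u^2\lesssim\chi^2(e-p),\qquad\chi^2e\lesssim\chi^2(e-p)+|\partial_x(\chi u)|^2+\gamma^2.\]
The kernel of $P_{<b_2\lambda}\partial_x$ has mass $O(b_2\lambda)$. Hence
\[B\lesssim(1+b_2^2\lambda^2)A+\|Z\|_{L^\infty L^2}^2+\sup_h\iint\big(\pi*|P_{\ge b_2\lambda}\partial_x(\chi u)|^2\big)_h|Z|^2.\]
For small $b_2$ and large $\lambda$, these two inequalities bound $A+\lambda^{-2}B$ as required.
\end{proof}

We now set up the induction. Define
\[\|g\|_{Y_{\kappa,L}}=\sup_{Q,h}\|(1_{\Omega_\kappa\cap Q}\,u)_h\,g\|_{L^2(\R^2)},\]
where $Q$ ranges over squares of side $L$. This seminorm is monotone in $|g|$ and invariant under translations in $x$. So convolution in $x$ with an integrable kernel is bounded for it. Put
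\[\sigma(n)=\tfrac14\max(0,n-\tfrac94),\qquad\tau=10^{-3}.\]
Let $\mathrm S(n,\kappa)$ be the following statement: for all dyadic $\lambda$, all $(\kappa,\lambda^n)$-cutoffs $\chi$, and $v\in\{u,u_t,u_x\}$,
\[\|P_\lambda(\chi v)\|_{L^\infty L^2}+\lambda^{-1/2}\|P_\lambda(\chi v)\|_{Y_{\kappa,\lambda^n}}\lesssim\lambda^{-\sigma(n)}.\]
Since $\|g\|_{Y_{\kappa,L}}\lesssim L^{1/2}\|g\|_{L^\infty L^2}$, the energy bound gives $\mathrm S(1,\frac14)$.

\begin{lemma}\label{l:step}
If $n\ge1$ and $\frac14\le\kappa<\kappa'\le\frac12$, then $\mathrm S(n,\kappa)$ implies $\mathrm S(n+\tau,\kappa')$.
\end{lemma}

\begin{proof}
We may assume $\lambda$ is large. Set
\[L=\lambda^{n+\tau},\qquad Y=Y_{\kappa,L},\qquad\delta=\lambda^{4\tau-\sigma(n)},\qquad\delta_*=\lambda^{-\sigma(n+\tau)}.\]
Then
\begin{equation}\label{e:exponents}
\delta\le\lambda^{5\tau}\delta_*,\qquad L^{1/2}\delta^2\le\lambda^{7/6}.
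\end{equation}
Fix $\kappa<\kappa_1<\kappa_2<\kappa'$, and a $(\kappa',L)$-cutoff $\chi_1$ supported in a square $Q$. Our goal is the bound $\delta_*$ for $P_\lambda(\chi_1v)$.

\medskip\noindent\emph{Step 1: Consequences of the hypothesis.}
Call a function \emph{basic} if it is a sum of boundedly many terms $\chi v$, with $\chi$ a $(\kappa,L)$-cutoff and $v\in\{u,u_t,u_x\}$. For dyadic $\nu$, split both the cutoff and the square in the definition of $Y$ into pieces of side $\nu^n$. For basic $f$, this gives
\begin{equation}\label{e:basic}
\|P_\nu f\|_{L^\infty L^2}+\nu^{-1/2}\|P_\nu f\|_Y\lesssim\nu^{-\sigma(n)}(1+L\nu^{-n})^4.
\end{equation}
The right side is $O(\delta)$ for $\nu\gtrsim\lambda$, and $O(\delta(\lambda/\nu)^{5n})$ for $\nu\le\lambda$. By summation if $\sigma(n)>0$, and by the energy bound otherwise,
\begin{equation}\label{e:tail}
\|P_{\ge b_2\lambda}f\|_{L^\infty L^2}\lesssim\delta.
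\end{equation}
If $f=\chi u$, then $f_x$ is basic, so \eqref{e:basic} improves by a factor $\nu^{-1}$. In particular, the case $v=u$ of our goal is settled.

More generally, if $N$ is smooth and $N(0)=0$, then
\begin{equation}\label{e:moser}
\|P_\nu N(\chi u)\|_Y\lesssim\nu^{-1/2}\delta\qquad\text{for }\nu\gtrsim\lambda.
\end{equation}
To see this, use Meyer's telescoping argument. With $f=\chi u$, write
\[N(f)=\sum_{\nu'}\big(N(P_{\le\nu'}f)-N(P_{<\nu'}f)\big)=\sum_{\nu'}n_{\nu'}P_{\nu'}f,\qquad\|\partial_x^kn_{\nu'}\|_{L^\infty}\lesssim\nu'^k.\]
It follows that $\|P_\nu N(f)\|_Y\lesssim\sum_{\nu'}\min(1,\nu'/\nu)^k\|P_{\nu'}f\|_Y$ for every $k$. Taking $k>5n+1$ gives \eqref{e:moser}.

\medskip\noindent\emph{Step 2: Normal form.}
Choose a slow $(\kappa_1,L)$-cutoff $\chi$ equal to $1$ at all points of $\Omega_{\kappa_2}$ within distance $10L$ of $Q$. Choose a $(\kappa,L)$-cutoff $\tilde\chi$ equal to $1$ on $\operatorname{supp}\chi$. Put $U=\chi u$ and $\tilde u=\tilde\chi u$. Write the equation as
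\[(\Box+\mu^2)u=uN_1(u)=au^2+u^2N_2(u),\qquad N_1(0)=N_2(0)=0.\]
Then
\[(\Box+\mu^2)U=UN_1(\tilde u)+G_1,\qquad(\Box+\mu^2)(\chi^2u)=aU^2+U^2N_2(\tilde u)+G_2.\]
Here each $G_j=[\Box,\chi^j]u$ is $\gamma$ times a basic function.

Let $\cQ$ be the symmetric bilinear Fourier multiplier in $x$ with symbol
\[\mu^{-2}\big(4(\xi_1^2+\xi_1\xi_2+\xi_2^2)+3\mu^2\big)^{-1}.\]
Define
\[B_0=2\cQ(U_t,U_t)+2\cQ(U_x,U_x)+\mu^2\cQ(U,U),\qquad B_1=4\partial_x\cQ(U_x,U_t)-2\mu^2\cQ(U,U_t).\]
With $g=(\Box+\mu^2)U$, direct computation gives
\[\partial_tB_0=B_1+4\cQ(U_t,g),\qquad\partial_tB_1+\omega^2B_0=U^2+4\partial_x\cQ(U_x,g)-2\mu^2\cQ(U,g).\]

Let $\Pi$ be a real smooth multiplier at scale $\lambda$, equal to $1$ on $[-4\lambda,-\lambda/4]$ and supported in $[-8\lambda,-\lambda/8]$. Let $\Pi'$ be a similar multiplier, equal to $1$ on the support of $\Pi$ and supported in $[-16\lambda,-\lambda/16]$. Set
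\[Z_0=\Pi(\partial_t+i\omega)(\chi^2u),\qquad Z=Z_0-a\Pi(B_1+i\omega B_0).\]
Writing $\cR(g)=4\partial_x\cQ(U_x,g)-2\mu^2\cQ(U,g)+4i\omega\cQ(U_t,g)$, we obtain
\begin{equation}\label{e:Z}
(\partial_t-i\omega)Z=\Pi G_2+f_1+f_2,
\end{equation}
where
\[f_1=-a\Pi\cR(G_1),\qquad f_2=\Pi\big(U^2N_2(\tilde u)-a\cR(UN_1(\tilde u))\big).\]

Decompose $\cQ=\sum_\nu\cQ_\nu$, where $\cQ_\nu$ has symbol supported in $|(\xi_1,\xi_2)|\sim\nu$. Its kernel has mass $O(\nu^{-2})$, and only $\nu\gtrsim\lambda$ contributes after applying $\Pi$. Suppose both inputs are basic. One of them has frequency $\sim\nu$, and we estimate it by \eqref{e:basic}. The other has frequency $\lesssim\nu$, so it is $O(\nu^{1/2})$ in $L^\infty$. The operators $\Pi\partial_x$ and $\Pi\omega$ cost a factor $\lambda$. Summing in $\nu$, we find
\begin{equation}\label{e:correction}
\|Z-Z_0\|_{L^\infty L^2}+\lambda^{-1/2}\|Z-Z_0\|_Y\lesssim\lambda^{-1/2}\delta,
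\end{equation}
and
\begin{equation}\label{e:f1}
\|f_1\|_{L^1L^2}\lesssim\lambda^{-1/2}\delta\log L,\qquad\|\Pi G_2\|_{L^1L^2}\lesssim\delta\log L.
\end{equation}

For $f_2$, put $\rho=(u^2+\lambda^{-2}e)^{1/2}$ and $\tilde\rho=1_{\operatorname{supp}\chi}\,\rho$. Note that $|U|\lesssim\tilde\rho$ and $|U_t|+|U_x|\lesssim\lambda\tilde\rho$. We claim that, over some measure space of parameters $\vartheta$,
\begin{equation}\label{e:f2}
f_2=\int\tilde\rho_{h(\vartheta)}\,g^\vartheta\dd\vartheta,\qquad\int\|g^\vartheta\|_{L^2(\R^2)}\dd\vartheta\lesssim\lambda^{-1/2}\delta.
\end{equation}
Each term of $f_2$ is trilinear. Telescope it according to the largest input frequency $\nu'$. One factor then carries $P_{\nu'}$, and the other two carry $P_{\le\nu'}$ or $P_{<\nu'}$. These last projections are superpositions of translations with bounded total mass. Of the two lower factors, one supplies $\tilde\rho$. The other is bounded by translates of $|\tilde u|$, and serves as the weight in the $Y$ norm of the highest factor. There are three cases.
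\begin{itemize}
\item In $\Pi(U^2N_2(\tilde u))$ we have $\nu'\gtrsim\lambda$, and a factor $U$ supplies $\tilde\rho$. By \eqref{e:moser}, the cost is $\nu'^{-1/2}\delta$.
\item In a term of $\cR$ involving $\cQ_\nu$, suppose the first argument is the highest factor. Then $\nu'\sim\nu$, and the factor $U$ in the second argument supplies $\tilde\rho$. By \eqref{e:basic}, the cost is $\lambda\nu^{-2}\nu^{1/2}\delta$.
\item Otherwise $\nu'\gtrsim\nu$, and the first argument supplies $\lambda\tilde\rho$. By \eqref{e:moser}, the cost is $\lambda^2\nu^{-2}\nu'^{-1/2}\delta$.
\end{itemize}
Each of the three sums is $O(\lambda^{-1/2}\delta)$, which proves \eqref{e:f2}.

\medskip\noindent\emph{Step 3: The weighted estimate.}
Let $J$ be an interval of length $O(L)$ that contains the time support of $\chi$ and all times within $L$ of those of $Q$. Define
\[[g]=\sup_{Q',h}\|(1_{\Omega_{\kappa_1}\cap Q'}\,\rho)_h\,g\|_{L^2(J\times\R)},\qquad\|g\|_S=\|g\|_{L^\infty L^2}+\lambda^{-3/4}\|g\|_{L^4L^\infty},\]
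with $Q'$ ranging over squares of side $L$. Apply Lemma \ref{l:bilinear} with $\pi$ a Dirac mass and with a slow $(\kappa,L)$-cutoff equal to $1$ on $\Omega_{\kappa_1}\cap Q'$. By \eqref{e:tail}, its last term is at most $C\lambda^{-2}\delta^2L^{1/2}\|g\|_{L^4L^\infty}^2$. So by \eqref{e:exponents}, any $g$ with frequencies in $[-16\lambda,-\lambda/16]$ satisfies
\begin{equation}\label{e:bracket}
[g]^2\lesssim\lambda^{2/3}\|g\|_S^2+\sup_h\iint_{J\times\R}|((\partial_t-i\omega)g)_h|\,|g|.
\end{equation}

On these frequencies $\omega''(\xi)\sim\lambda^{-3}$. Van der Corput's lemma bounds the kernel of $e^{it\omega}\Pi'^2$ by $C\lambda^{3/2}|t|^{-1/2}$, and the $TT^*$ argument gives the usual Strichartz estimate. With \eqref{e:bracket}, we get
\begin{equation}\label{e:free}
\|e^{it\omega}\Pi'f\|_S\lesssim\|f\|_{L^2},\qquad[e^{it\omega}\Pi'f]\lesssim\lambda^{1/3}\|f\|_{L^2}.
\end{equation}
Compose the first estimate with the dual of the second. This shows that the operator
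\[g\mapsto\int_Je^{i(t-t')\omega}\Pi'^2(\tilde\rho_hg)(t')\dd t'\]
has norm $O(\lambda^{1/3})$ from $L^2L^2$ to $S$. The same bound holds when the integral is restricted to $t'<t$. For the $L^\infty L^2$ norm this is immediate. For the $L^4L^\infty$ norm it is the Christ-Kiselev lemma \cite{CK}, which states that this restriction preserves boundedness from $L^p_t$ to $L^r_t$ when $p<r$.

Since $Z$ vanishes at the start of $J$, equations \eqref{e:Z}, \eqref{e:f1} and \eqref{e:f2} give $\|Z\|_S\lesssim\delta\log L$. Then \eqref{e:bracket} gives $[Z]^2\lesssim\lambda^{2/3}\delta^2\log^2L+\lambda^{-1/2}\delta[Z]$. Therefore
\begin{equation}\label{e:weighted}
\lambda^{-1/2}[Z]\lesssim\lambda^{-1/6}\delta\log L\lesssim\delta_*.
\end{equation}

Let $P_\lambda^-$ be the negative-frequency half of $P_\lambda$. The operator $P_\lambda^-\chi_1(1-\Pi)$ has norm $O(\lambda^{-\infty})$ on $L^2$, and the kernel of $\Pi(i\omega+\partial_x)$ has mass $O(\lambda^{-1})$. Since $\chi=1$ near $\operatorname{supp}\chi_1$, the difference
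\[P_\lambda^-(\chi_1\partial_-u)-P_\lambda^-(\chi_1Z)\]
obeys the bound \eqref{e:correction}. Positive frequencies are handled by complex conjugation, and $\partial_+u$ by time reversal. So \eqref{e:weighted} proves the weighted half of $\mathrm S(n+\tau,\kappa')$.

If $\sigma(n+\tau)=0$, the other half is the energy bound. From now on we assume $\sigma(n+\tau)>0$. It remains to show that
\begin{equation}\label{e:goal}
\|\chi_1Z(t_0)\|_{L^2}\lesssim\delta_*
\end{equation}
for each $t_0$ in the time range of $Q$.

\medskip\noindent\emph{Step 4: Propagation.}
Let $\|f\|_{L^2}=1$ and $z(t)=e^{i(t-t_0)\omega}\Pi'(\chi_1(t_0)f)$. Then $\langle\chi_1Z(t_0),f\rangle=\langle Z,z\rangle(t_0)$. The group velocities of $z$ lie in $[0.9,1]$. By non-stationary phase, for $t\ge t_0$ the kernel of $e^{i(t-t_0)\omega}\Pi'$ has mass $O(\lambda^{-\infty})$ outside
\[\big[\tfrac34(t-t_0)-(\kappa'-\kappa_2),\ 2(t-t_0)+1\big].\]
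Recall that $\kappa'\le\frac12$. Thus for $t_0\le t\le t_0+L$, the wave $z$ is $O(\lambda^{-\infty})$ in $L^2_x$ outside
\[\cK=\{t_0\le t\le t_0+L,\ x\ge\kappa_2\langle t\rangle+\tfrac14(t-t_0),\ \operatorname{dist}((t,x),Q)\le5L\}.\]
The same is true of $\Pi z$. Since $G_2=0$ on $\cK$, the first term in \eqref{e:Z} is negligible when paired with $z$. By \eqref{e:f1}, \eqref{e:f2} and \eqref{e:free},
\[|\langle Z,z\rangle(t)-\langle Z,z\rangle(t_0)|\lesssim\lambda^{-1/6}\delta\qquad\text{for }t_0\le t\le t_0+L.\]

With $v_0=\Pi(\chi^2u)$, we have
\[\langle Z_0,z\rangle=\frac{\mathrm d}{\mathrm dt}\langle v_0,z\rangle+2\langle i\omega v_0,z\rangle.\]
Put $g=i\omega\partial_x^{-1}\Pi(\chi^2u_x)$. By Step 1, $\|g\|_{L^\infty L^2}\lesssim\delta$, and both $v_0$ and $i\omega v_0-g$ are $O(\lambda^{-1}\delta)$ in $L^\infty L^2$. Average over $t_0+L/2\le t\le t_0+L$, and let $\cK'$ be the corresponding part of $\cK$. Using \eqref{e:correction}, we obtain
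\begin{equation}\label{e:average}
|\langle Z,z\rangle(t_0)|\lesssim\delta_*+\frac1L\iint_{\cK'}|g||z|.
\end{equation}

\medskip\noindent\emph{Step 5: The virial estimate.}
Let $\eps=\delta_*^2\le1$, so that $L=\lambda^{9/4}\eps^{-2}$. Choose
\[\eta=\lambda^{-1/8}\eps^2,\qquad m=\min(\lambda^{1/40}\eps,\lambda^{-1/40}),\qquad\ell=m/\eta.\]
Then $\eta L=\lambda^{17/8}$ and $\ell^{-1}\le\lambda^{-1/10}\eps$. The pair $(\eta,\ell)$ is admissible, and
\[q=m^2+\ell^{-2}\lesssim\min(\eps,\lambda^{1/20}\eps^2),\qquad q+(q/L)^{1/4}\lesssim\eps.\]
The function $g$ is the convolution of $\chi^2u_x$ with a kernel of bounded mass, and of mass $O(\lambda^{-\infty})$ outside $[-1,1]$. Proposition \ref{p:virial} therefore gives $\iint_{\cK'\cap\cG}|g|^2\lesssim L\eps$. So $\cK'\cap\cG$ contributes $O(\delta_*)$ to \eqref{e:average}.

To treat $\cK'\setminus\cG$, we first check that for every time and every interval $A$ of length $O(1/\eta)$,
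\begin{equation}\label{e:self}
\int_A|P_{\ge b_2\lambda}U_x|^2\dd x\lesssim\lambda^{10\tau-1/40}\,m.
\end{equation}
If $\eps\le\lambda^{-1/20}$, then $m=\lambda^{1/40}\eps$, and this follows from \eqref{e:tail} and \eqref{e:exponents}. Otherwise $m=\lambda^{-1/40}$ and $1/\eta\le\lambda^{9/40}\ll\lambda^{1/3}$, and it follows from Lemma \ref{l:start}.

Points of $\cK'$ have $x\ge L/8\gg1/\eta$, and $\chi=1$ within horizontal distance $L/8$ of them. Let $\pi_r$ be the uniform probability measure on $[-r,r]$. By the definition of $\cG$, at each point of $\cK'\setminus\cG$ we have $\pi_r*(\chi^2e)\gtrsim\eta$ for some $r=2^j\ell\lesssim1/\eta$ with $j\ge0$. Apply Lemma \ref{l:bilinear} to $z$ with each of these $O(\log L)$ measures. By \eqref{e:self},
\[\frac1L\iint_{\cK'\setminus\cG}|z|^2\lesssim\sum_r\Big(\frac{\lambda^2\log L}{\eta L}+\lambda^{10\tau-1/40}\frac m{\eta r}\Big)\lesssim\lambda^{10\tau-1/40}.\]
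By the Cauchy-Schwarz inequality, $\cK'\setminus\cG$ contributes to \eqref{e:average} at most
\[C\delta\lambda^{5\tau-1/80}\le C\delta_*\lambda^{10\tau-1/80}\le C\delta_*.\]
This proves \eqref{e:goal}.
\end{proof}

\begin{proof}[Proof of Proposition \textup{\ref{p:smooth}}]
Finitely many applications of Lemma \ref{l:step} give $\mathrm S(1+j\tau,\frac12)$, for any $j\ge1$. A bump function of fixed size supported in $\Omega_{1/2}$ is a cutoff for every $L\ge1$. Hence all $x$-derivatives of $u$ and $u_t$ are bounded on $\{x\ge1+|t|/2\}$, with constants depending only on $W$, $E$ and the order. The equation then bounds the remaining derivatives.
\end{proof}

\section{Conclusion of the proof}\label{s:conclusion}

For an integer $n\ge R$, let $\cS_n(V)$ be the set of continuous solutions $\psi$ of \eqref{e:F} on $\R^2$ such that $|\psi|\le n$ and
\begin{equation}\label{e:Sn}
|\partial^\alpha\psi|\le\max_{1\le E\le n}C_\alpha(W,E)\quad\text{on }\{|x|\ge n+|t|/2\},\quad\text{for all }\alpha.
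\end{equation}

\begin{proof}[Proof of Theorem \textup{\ref{t:smooth}}]
By Propositions \ref{p:limit} and \ref{p:smooth}, every limit solution belongs to some $\cS_n(V)$. Regard \eqref{e:F} as a semilinear wave equation with $x$ as the evolution variable. Any $\psi\in\cS_n(V)$ has smooth Cauchy data on the segment $\{x=X,\ |t|\le2(X-n)\}$. Since $\psi$ is bounded, d'Alembert's formula and Gronwall's inequality propagate smoothness to the triangle
\[\{x\le X,\ |t|\le X+x-2n\}.\]
These triangles exhaust $\R^2$ as $X\to\infty$.
\end{proof}

The same argument shows that $\cS_n(V)$ is bounded in $C^\infty(\R^2)$, uniformly for $V$ in bounded subsets of $\cV$. For $x_0$ in the interior of $I$, it follows that the set
\[\mathcal B(n,x_0)=\{V\in\cV:|\psi_t(0,x_0)|\ge1/n\text{ for some }\psi\in\cS_n(V)\}\]
is closed.

\begin{proposition}\label{p:shy}
The set $\mathcal B(n,x_0)$ is shy, and hence nowhere dense.
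\end{proposition}

\begin{proof}
Let $X=2n+R+10$. The \emph{trace} of $\psi\in\cS_n(V)$ is the restriction of $(\psi,\psi_t,\psi_x)$ to the two segments $\{x=\pm X,\ |t|\le2(X-n)\}$. The triangle determined by either segment contains $\{|t|\le10,\ |x|\le R\}$.

By \eqref{e:Sn}, all traces lie in a single set, independent of $V$, that is bounded in every $C^k$. By the Kolmogorov-Tikhomirov entropy bound, for each $k$ this set can be covered by $\exp(C_k\eps^{-1/k})$ sets of diameter $\eps$ in the uniform norm. Put $h_j=2^{-j}$ and $a_j=h_j^{k_j}$. We let $k_j\to\infty$ so slowly that, for large $j$, the traces are covered by at most $\exp(h_j^{-1/2})$ \emph{cells} of diameter $a_jh_j^2$.

Choose $g_1,g_2\in C_c^\infty(-\frac12,\frac12)$ with $\int g_1=1$ and $g_2(y)=y$ near $0$. With independent uniform signs $\xi_{j,i}=\pm1$, define
\[V_\xi(x,\phi)=\sum_{j\ge j_0}a_j\sum_{|i|\le n/h_j}\xi_{j,i}\,g_1\Big(\frac{x-x_0}{h_j^2}\Big)g_2\Big(\frac\phi{h_j}-i\Big).\]
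Here $j_0$ is large enough that the support lies in $I\times\R$. Since $k_j\to\infty$, the series converges in $\cV$, uniformly in $\xi$. So the law of $V_\xi$ has compact support. Fix any $V_0\in\cV$. We must show that $V_0+V_\xi\in\mathcal B(n,x_0)$ has probability zero. The constants below may depend on $V_0$, but not on $j$ or $\xi$.

Let $j$ be large, and write $h=h_j$ and $a=a_j$. Suppose that $\xi$ and $\tilde\xi$ differ only at level $j$, and let $F$ and $\tilde F$ be the corresponding nonlinearities. Suppose also that $\psi\in\cS_n(V_0+V_\xi)$ and $\tilde\psi\in\cS_n(V_0+V_{\tilde\xi})$ have traces in the same cell. We claim that
\begin{equation}\label{e:signs}
\xi_{j,i}=\tilde\xi_{j,i}\qquad\text{whenever }\psi(t,x_0)=ih\text{ for some }|t|\le1.
\end{equation}

The two equations agree for $|x-x_0|\ge h^2$. Evolving in $x$ from each side, we see that $\psi-\tilde\psi$ and its first derivatives are $O(ah^2)$ on $\{x=x_0\pm h^2,\ |t|\le5\}$. Between these lines, $F-\tilde F=O(a/h)$. In d'Alembert's formula this source is integrated over a triangle of area $O(h^4)$. So $\psi-\tilde\psi=O(ah^2)$ in the strip as well, for $|t|\le2$.

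Now integrate $\partial_+\partial_-(\psi-\tilde\psi)=\tilde F(x,\tilde\psi)-F(x,\psi)$ along the characteristic that crosses the strip through $(t,x_0)$. This gives
\[\int_{-h^2}^{h^2}(F-\tilde F)\big(x_0+r,\psi(t+r,x_0+r)\big)\dd r=O(ah^2).\]
If $\psi(t,x_0)=ih$, then $\psi/h-i=O(h)$ on this segment. The left side is then exactly $ah(\xi_{j,i}-\tilde\xi_{j,i})$. For large $j$, this proves \eqref{e:signs}.

Condition on the signs at all levels other than $j$, and fix a cell. Suppose that some choice of the level $j$ signs admits a solution $\psi\in\cS_n(V_0+V_\xi)$ with trace in this cell and $|\psi_t(0,x_0)|\ge1/n$. Since $\psi_{tt}$ is locally bounded, $\psi(\cdot,x_0)$ sweeps out an interval of length bounded below for $|t|\le1$. By \eqref{e:signs}, every other such choice agrees with this one on a fixed set of at least $1/(Ch)$ indices. These choices thus have conditional probability at most $2^{-1/(Ch)}$. Summing over the cells, we find
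\[\mathbb P\big(V_0+V_\xi\in\mathcal B(n,x_0)\big)\le\exp(h_j^{-1/2})\,2^{-1/(Ch_j)}.\]
The right side tends to zero as $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{t:main}}]
Let $\mathcal N$ be the union of the exceptional set of Lemma \ref{l:stat} and all the sets $\mathcal B(n,x_0)$ with $x_0$ rational. It is meager and shy. Let $V\notin\mathcal N$, and let $\psi$ be a limit solution of a finite-energy solution $\phi$.

Every time translate of $\psi$ is again a limit solution, so it lies in some $\cS_n(V)$. The sets $\cS_n(V)$ increase with $n$. Hence $\psi_t(t,x_0)=0$ for all $t$ and all rational $x_0$ in the interior of $I$. By continuity, $\psi_t=0$ on $\R\times I$. Since $\psi_t$ solves $(\Box+F_\phi(x,\psi))\psi_t=0$, uniqueness for the evolution in $x$ gives $\psi_t\equiv0$.

By Theorem \ref{t:smooth}, the forward orbit of $\phi$ is precompact in $H^1_{\rm loc}\times L^2_{\rm loc}$. Its set of limit points is therefore nonempty and connected. We have shown that this set consists of finite-energy stationary solutions. By Lemma \ref{l:stat} it is a single point $(K_+,0)$, and the orbit converges to it. The case $t\to-\infty$ follows by time reversal.
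\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{c:stab}}]
The spectral assumption makes the Hessian of the energy at $(K,0)$ coercive on $H^1\times L^2$. By conservation of energy, a solution starting at a small distance $\eps$ from $(K,0)$ stays within $C\eps$ of it. Passing to the limit on bounded intervals gives $\|K_\pm-K\|_{H^1(\R)}\le C\eps$. By the inverse function theorem, $K$ is the only stationary solution in a small $H^1$ neighborhood of $K$. Hence $K_\pm=K$.
\end{proof}

\end{document}
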